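\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\tW}{\widetilde W}
\newcommand{\HHH}{\mathrm{HHH}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pos}{pos}
\newcommand{\arm}{\mathrm{arm}}
\newcommand{\leg}{\mathrm{leg}}

\title{Homology of torus knots of types $B$, $C$ and $D$}
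\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A torus knot closes a power of the Coxeter braid of type $A$, and Mellit wrote
its triply graded Khovanov-Rozansky homology as a sum over Dyck paths. We extend
this to the remaining classical Weyl groups. In types $B$, $C$ and $D$, for every
positive exponent prime to the Coxeter number, the homology is given in all three
gradings by a cancellation-free sum over lattice paths in a rectangle. The proof
compares two affine pavings of an exotic affine Springer fiber.
\end{abstract}

\maketitle

\section{From braids to affine Springer fibers}

\subsection{Khovanov-Rozansky homology}
Let $W$ be an irreducible Weyl group of rank $n\geq2$, with Coxeter number $h$ and
reflection representation $\fh$. Khovanov's construction \cite{Kh} applies to its
braid group. Put $R=\CC[\fh]$, with linear forms in degree $1$, and send the $i$-th
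generator to the Rouquier complex
\[
T_i=\left(R\otimes_{R^{s_i}}R\to R\right),
\]
placed in homological degrees $1$ and $0$. To the complex of a braid apply
$\Ext^l_{R\otimes R}(R,-)$ term by term, and take homology. We count a class of
polynomial degree $d$, homological degree $b$ and Hochschild degree $l$ by the
monomial $t^d(qt)^{-b/2}(at)^l$, and call the resulting series $\HHH$. For the
symmetric group this is the series of \cite{Me} without the signs and without the
factor $1/(1-t)$.

Throughout, $m$ is a positive integer prime to $h$, and
\[
\beta=(T_1\cdots T_n)^m,\qquad \nu=\frac mh,\qquad \delta=\frac{(m-1)n}2 .
\]
The conjugacy class of $\beta$ does not depend on the order of the generators. In
type $A$ its closure is the $(m,n+1)$-torus knot. Our formula for $\HHH(\beta)$ in
the other classical types is Theorem \ref{thm:main}.

Let $L=\bigoplus_{j=0}^{2\delta}L_j$ be the irreducible quotient of the polynomial
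representation of the rational Cherednik algebra of $W$ with parameter $\nu$. By
\cite{BEG} it is the quotient of $\CC[\fh]$ by a regular sequence spanning a copy of
$\fh$ in degree $m$. So $\dim L=m^n$ and $L_j\cong L_{2\delta-j}$.

\subsection{Stokes data}
Let $G$ be the simply connected group with Weyl group $W$. Choose root vectors for
the simple roots and for the lowest root $-\vartheta$, and put
\[
x=\nu\rho^\vee,\qquad \gamma=e_{\alpha_1}+\dots+e_{\alpha_n}+z^me_{-\vartheta}.
\]
If $z^se_\alpha$ is given degree $\alpha(x)+s$, then $\gamma$ has degree $\nu$. Its
value $\gamma_1$ at $z=1$ is Kostant's cyclic element, whose centralizer is a maximal
torus $T'$. The element $\dot w=\exp(2\pi ix)$ multiplies $\gamma_1$ by
$e^{2\pi i\nu}$. It acts on $T'$ as the $m$-th power of a Coxeter element and fixes
only the center of $G$.

List in increasing order the angles $\phi_j$ ($j\in\Z$) for which
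$e^{i\nu\phi_j}\alpha(\gamma_1)\in\RR_{<0}$ for some root $\alpha$ of $T'$, and let
$U_j$ be generated by the subgroups of these roots. Let $B^j\supset T'$ be the Borel
subgroup whose roots satisfy $\operatorname{Im}(e^{i\nu\phi}\alpha(\gamma_1))>0$ for
$\phi_j<\phi<\phi_{j+1}$. The vector $\operatorname{Im}(e^{i\nu\phi}\gamma_1)$ rotates
in a Coxeter plane. Hence $\phi_{j+1}-\phi_j=\pi/m$, and the relative position $w_j$
of $(B^{j-1},B^j)$ alternates between the two factors of a bipartite Coxeter element.
The positive braid $w_1\cdots w_{2m}$ is therefore conjugate to $\beta$. Writing $gB$
for $gBg^{-1}$, we see from the definitions that
\begin{itemize}
\item $B^{j+h}$ is opposite to $B^j$, and $B^{j+2m}=\dot wB^j$;
\item $U_j$ lies in each of $B^{j-h},\dots,B^{j-1}$, and acts simply transitively on
the Borel subgroups in position $w_j$ from $B^{j-1}$.
\end{itemize}

Let $Z$ be the variety of tuples $(g,B',B_0,\dots,B_{2m})$ in which $g$ is a
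unipotent element of the Borel subgroup $B'$, the pair $(B_{j-1},B_j)$ is in position
$w_j$, and $B_{2m}=gB_0$. Let
\[
Y=\{(u_1,\dots,u_{2m},B'):\ u_j\in U_j,\ u_1\cdots u_{2m}\dot w
\text{ is a unipotent element of }B'\}.
\]
Both are pulled back from the Springer resolution, so $W$ acts on their cohomology.
We normalize Springer actions to be trivial on $H^0$.

\begin{lem}
We have $Z\cong G_{\mathrm{ad}}\times Y$, and $Y$ is smooth of dimension $2\delta$.
\end{lem}
\begin{proof}
Continue a chain in both directions by $B_{j+2m}=gB_j$. Any $h$ consecutive $w_j$ form
a reduced factorization of the longest element. So there is $g_0\in G$, unique up to
$T'$, with $B_j=g_0B^j$ for $-h\le j\le0$. There are then unique $u_j\in U_j$ such
that $g_j=g_0u_1\cdots u_j$ takes $B^j$ to $B_j$. By induction $g_j$ takes $B^i$ to
$B_i$ for $j-h\le i\le j$. For $j=2m$ the element $gg_0\dot w^{-1}$ does the same, so
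$g_0^{-1}gg_0\in u_1\cdots u_{2m}\dot w\,T'$. Exactly one choice of $g_0$ modulo the
center makes the factor in $T'$ trivial. For the inverse map put
$u_{j+2m}=\dot wu_j\dot w^{-1}$ and $B_j=g_jB^j$ for all $j\in\Z$.

Now forget $B'$ and allow any $g\in G$. This gives a smooth variety of dimension
$\dim G+mn$, and it suffices to show that its map to $G$ is a submersion. The image of
the differential contains $(\Ad g-1)\fg$. It also contains the Lie algebra of $B_j$ for
$0\le j\le 2m$, since for $b\in B_j$ we may replace $g,B_j,\dots,B_{2m}$ by
$bg,bB_j,\dots,bB_{2m}$. A vector orthogonal to the image is thus fixed by $g$ and
lies in the nilradical of every $B_j$, $j\in\Z$. Two of these are opposite, so the
vector is zero.
\end{proof}

We use two results of Trinh \cite[Theorems 2, 3, 7 and Corollaries 11, 13]{Tr}. They
are stated there for $Z/G$ over finite fields of large characteristic. We transfer them
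to $\CC$ by the usual comparison theorem, and to the cohomology of $Y$ by Poincar\'e
duality.

\begin{thm}[Trinh]\label{thm:trinh}
For $i,j\in\frac12\Z$ let $H^{2i,j}$ be the part of weight $2j$ of $H^{2i}(Y)$. Then
\[
\HHH(\beta)=\sum_{l,i,j}a^lq^{j-i-\delta}t^{\delta-i}\dim\Hom_W(\Lambda^l\fh,H^{2i,j}),
\]
and $\sum_i(-1)^{2i}[H^{2i,j}]=[L_j]$ in the representation ring of $W$.
\end{thm}

Let $\Fl_\gamma$ be the affine Springer fiber of $\gamma$ in the affine flag variety.

\begin{prop}\label{prop:RH}
There is a $W$-equivariant isomorphism of graded rings $H^*(Y)\cong H^*(\Fl_\gamma)$.
\end{prop}
\begin{proof}
Let $K\subset G((z^{-1}))$ be generated by the Moy-Prasad subgroup of degrees
$\le-\nu$ and by the part of negative degree of the centralizer of $\gamma$. Consider
$G$-bundles on $\mathbb P^1$ with a $\lambda$-connection and the following data. At $0$
there is a simple pole, with a Borel reduction whose nilradical contains the residue.
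At $\infty$ there is a $K$-level structure in which the connection equals
$\lambda z\partial_z-\gamma$ up to terms of degree $\le0$. By \cite{BBMY} these form an
algebraic space, smooth of relative dimension $2\delta$ over the $\lambda$-line. The
fiber $\lambda=0$ receives a map from $\Fl_\gamma$, and the cohomology of the total
space restricts isomorphically to $\Fl_\gamma$ and to the fiber $\cM$ over $\lambda=1$.
These spaces and maps are pulled back from the Springer resolution along the residue,
so the restrictions commute with $W$. It remains to identify $\cM$ with $Y$.

For a point of $\cM$, a unique element of $K$ takes the connection to
$\nabla_0=z\partial_z+x-\gamma$. Indeed, we remove the unwanted terms one degree at a
time. Those orthogonal to the centralizer are removed using $\ad\gamma$. Those in the
centralizer have negative degree, and are removed using $z\partial_z+\ad x$, which
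multiplies by the degree. So a level structure is the same as a formal isomorphism
with $\nabla_0$.

A fundamental solution of $\nabla_0$ is $\Psi=z^{-x}\exp(z^\nu\gamma_1/\nu)$. We apply
the Stokes classification for a regular semisimple leading term \cite[\S2]{Bo} in the
variable $z^{1/2h}$, equivariantly for the deck group. It says that a germ at $\infty$
with a formal isomorphism to $\nabla_0$ has canonical fundamental solutions $\Psi_j$ on
the sectors $\phi_j<\arg z<\phi_{j+1}$, asymptotic to the image of $\Psi$. They depend
holomorphically on parameters and satisfy $\Psi_j=\Psi_{j-1}u_j$ with $u_j\in U_j$.
The tuple $(u_1,\dots,u_{2m})$ classifies such germs, and every tuple occurs.

The inverse monodromy of $\Psi_0$ is $g=u_1\cdots u_{2m}\dot w$. For a point of $\cM$ it
is unipotent, and $\Psi_0\,g^{\log z/2\pi i}$ extends to a trivialization at $0$ in which
the residue is a nonzero multiple of $\log g$. The Borel reduction thus gives a point of
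$Y$. This map $\cM\to Y$ is bijective: glue a germ to Deligne's extension at $0$ and
apply GAGA. If two families over a reduced base have the same image, the products
$\Psi'_j\Psi_j^{-1}$ glue to an isomorphism between them, so $\cM$ is separated. We
obtain a holomorphic bijection of complex manifolds, hence an isomorphism. It is
compatible with the two Springer resolutions under the exponential map.
\end{proof}

\section{The main construction}

\subsection{The affine Springer fiber}
Types $B_n$ and $C_n$ have the same Soergel bimodules, so from now on $G$ is
$\mathrm{Sp}_{2n}$, with $h=2n$, or $\mathrm{Spin}_{2n}$, with $h=2n-2$ and $n\ge3$. In
both cases $m=2k+1$ and $\delta=nk$.

By a \emph{root} we now mean an affine root of type $C$ on $\RR^n$: a short root
$\pm y_i\pm y_j+s$ or a long root $\pm2y_i+s$, with $s\in\Z$. In type $D$ only the short
ones are roots of $G$. Let $\tW=\Z^n\rtimes W_B$ be the affine Weyl group of type $C$.
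Let $\alpha_0,\dots,\alpha_n$ be the simple roots of the alcove
$A=\{\frac12>y_1>\dots>y_n>0\}$, and fix a generic point $o\in A$. Put $\nu_\alpha=\nu$
for short $\alpha$. For long $\alpha$ put $\nu_\alpha=\nu_0$, where $\nu_0=\nu$ in type
$C$ and $\nu_0=0$ in type $D$. Then
\[
x_i=(n-i)\nu+\nu_0/2,\qquad (n-1)\nu+\nu_0=m/2 .
\]
In type $C$ the stabilizer of $x$ in $\tW$ is trivial. In type $D$ it is generated by the
reflections in the two long walls of $mA$, and the four images of $mA$ fill the dilated
alcove of type $D$. In both cases
\[
\Sigma=\{w^{-1}x:\ w\in\tW,\ wA\subset mA\}
\]
consists of $m^n$ points. By \cite{So,GKM}, the orbits of the Iwahori subgroup of $x$ pave
$\Fl_\gamma$ by affine spaces indexed by $\xi\in\Sigma$, of dimension
\[
d(\xi)=\#\{\alpha:\alpha(\xi)>0>\alpha(o)\}-\#\{\alpha:\alpha(\xi)>\nu,\ \alpha(o)<0\},
\]
where $\alpha$ runs over the roots of $G$.

The grading gives an action of $\CC^*$ on $\Fl_\gamma$ with one fixed point in each cell.
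Let $M$ be the equivariant cohomology, with the equivariant parameter specialized so that
weights are equal to degrees. Let $F_i\subset M$ be the image of the classes of degree
$\le2i$, so that $\gr^FM=H^*(\Fl_\gamma)$. By localization $M$ is the ring of functions on
$\Sigma$, and Chern classes give the restriction map $\CC[y]\to M$. We need the following
facts.
\begin{enumerate}
\item[(F1)] \cite{OY} The affine Weyl group of $G$ acts on $M$, preserving $F$ and
inducing the Springer action. The reflection in a simple root $\alpha$ acts by
\begin{equation}\label{eq:DL}
f\mapsto f-(\alpha-\nu_\alpha)\,\partial_\alpha f,\qquad
\partial_\alpha f=(f-f\circ s_\alpha)/\alpha .
\end{equation}
Under this group together with $\CC[y]$ the module $M$ is irreducible.
\item[(F2)] \cite{OY} Up to a scalar and an additive constant, $\Omega=\sum y_i^2$ is the
equivariant Chern class of the determinant bundle. So $\Omega F_i\subset F_{i+1}$, and
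$\Omega$ induces multiplication by a class $\omega\in H^2(\Fl_\gamma)$ which commutes with $W$.
\item[(F3)] \cite{Yu} The $W$-invariant part of the group algebra of the coroot lattice acts
on $H^*(\Fl_\gamma)$ through the component group of the centralizer of $\gamma$. Here that
group is the center of $G$, which acts trivially. So invariants in the augmentation ideal
map $F_i$ to $F_{i-1}$.
\end{enumerate}

\subsection{The exotic model}
We replace $\fg$ by a representation with the same weights, up to factors of $2$, and with
one more symmetry. Let $V$ be the standard representation of $\mathrm{Sp}_{2n}$, with basis
$e_{\pm1},\dots,e_{\pm n}$, and put $y_{-i}=-y_i$. Let $N=\Lambda^2V\oplus V\oplus V$. For
$\kappa\in\RR$ put $x^\kappa=x+(\kappa,\dots,\kappa)$. We label the weight vectors of $N((z))$
by roots and grade them as follows:
\[
\begin{array}{l|l|l}
\text{vector}&\text{label }\alpha&\text{degree}\\ \hline
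z^se_i\wedge e_j\quad(i\ne-j)&y_i+y_j+s&\alpha(x^\kappa)-\nu\\
z^se_i\text{ in the first }V&2y_i+2s&\tfrac12(\alpha(x^\kappa)-\nu_0)-\kappa\\
z^se_i\text{ in the second }V&2y_i+2s+1&\tfrac12(\alpha(x^\kappa)-\nu_0)+\kappa
\end{array}
\]
Each root occurs once, and we identify a vector with its label. The remaining vectors
$z^se_i\wedge e_{-i}$ are called \emph{imaginary} and have degree $s-\nu$. This grading is
compatible with the grading of $\mathfrak{sp}_{2n}((z))$ by $x^\kappa$. The vector
\[
\gamma^e=\Big(\sum_{i=1}^{n-1}e_i\wedge e_{-i-1},\ e_n,\ z^ke_{-1}\Big)
\]
has degree $0$ for every $\kappa$, and its labels are the walls of $mA$.

Regard $\Lambda^2V$ as a space of endomorphisms of $V$. The last two components of $\gamma^e$
generate $V((z))$ under the first, so the map $\mathfrak{sp}_{2n}((z))\to N((z))$,
$u\mapsto u\gamma^e$, is injective. The coefficient of $\kappa$ in a degree is $0$ or $\pm2$.
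For each sign, the part with coefficient $\pm2$ has dimension $\binom{n+1}2$ over $\CC((z))$
in both spaces. Hence the image has a homogeneous complement on which \emph{the degree does
not depend on $\kappa$}. Let $S$ be the part of this complement with degree in $(0,C_0]$, for
a large constant $C_0$.

For $p\in\RR^n$ let $P_p$ be the parahoric subgroup of $p$ and $W_p\subset\tW$ its stabilizer.
For a $P_p$-stable lattice $H\subset N((z))$ spanned by weight vectors put
\[
X(p,H)=\{(gP_p,s)\in \mathrm{Sp}_{2n}((z))/P_p\times S:\ g^{-1}(\gamma^e+s)\in H\}.
\]
We always let $\CC^*$ act by the grading with $\kappa=0$. An equivariant Borel-Moore class
on $X(p,H)$ with finite-dimensional support can be pushed forward to the ambient product.
After the Thom isomorphism for $S$ it pairs with Chern classes, and so gives a linear
functional on $\CC[y]^{W_p}$. Let $\cL_d(p,H)$ be the space of functionals that come from
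classes of degree $2(d+\dim S)$. Note that $\cL_{d+1}\subset\cL_d$.

\begin{lem}\label{lem:paving}
Fix $(p_0,H)$, write $H_p=wH$ for $p=wp_0$, and suppose that
$\Pi=\{p\in\tW p_0:\gamma^e\in H_p\}$ is finite. If $C_0$ is large, then for every rational
$\kappa$ with $x^\kappa$ on no wall, the orbits of the Iwahori subgroup of $x^\kappa$ pave
$X(p_0,H)$ by $\CC^*$-stable affine spaces indexed by $\Pi$. The cell of $p$ has dimension
$\dim S+d_\kappa(p)$, where
\[
d_\kappa(p)=\#\{\alpha:\alpha(x^\kappa)>0>\alpha(p)\}
-\#\{\text{weight vectors of positive degree not in }H_p\}.
\]
In particular $\cL_d(p_0,H)$ is spanned by the functionals of the closures of the cells with
$d_\kappa(p)\ge d$.
\end{lem}
\begin{proof}
The pro-unipotent radical of the Iwahori subgroup preserves $\gamma^e+N_{>0}$. So the orbit
$O_p$ of $p$ contributes only if $p\in\Pi$. In that case its contribution is the zero locus of
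a section of a bundle on $O_p\times S$ with fiber $N_{>0}/(N_{>0}\cap H_p)$. The differential
of this section at $(p,0)$ is surjective, because $N_{>0}$ is the sum of
$\mathfrak{sp}_{2n}((z))_{>0}\,\gamma^e$, of $S$, and of a part of the complement which lies in
$H_p$ for large $C_0$. The grading with parameter $\kappa$ contracts the zero locus to $(p,0)$.
So the zero locus is smooth of the expected dimension, and is an affine space.
\end{proof}

We apply this lemma to finitely many pairs $(p_0,H)$, and choose one $C_0$ for all of them.

\subsection{Transformation rules}
The definitions of $X(p,H)$ and $\cL_d(p,H)$ also make sense in the \emph{adjoint model}, in
which $(\mathrm{Sp}_{2n},N,\gamma^e,S)$ is replaced by $(G,\fg,\gamma,0)$ and only the roots of
$G$ are used. The following rules hold in both models.
\begin{enumerate}
\item[A)] If $H'\subset H$, then $\cL_d(p,H')\subset\cL_d(p,H)$.
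\item[B)] If $H/H'$ is spanned by $b$ roots, then composition with the product of their
$\alpha-\nu_\alpha$ maps $\cL_d(p,H)$ to $\cL_{d-b}(p,H')$.
\item[C)] If $p$ lies in the closure of the alcove of a generic point $p'$ and $H$ is
$P_p$-stable, then restriction to invariants maps $\cL_d(p',H)$ to $\cL_d(p,H)$.
\item[D)] In the same situation let $\partial_p$ be the divided difference operator of the
longest element of $W_p$, of length $b$. Composition with $\partial_p$ maps $\cL_d(p,H)$ to
$\cL_{d+b}(p',H)$.
\end{enumerate}
Rules A) and C) are proper pushforward, and D) is smooth pullback. Rule B) is the localized
Euler class of the bundle with fiber $H/H'$, a section of which cuts out $X(p,H')$.

Let $H^+$ be spanned by the roots positive on $A$ and the imaginary vectors with $s\ge1$. In
the adjoint model $X(o,H^+)=\Fl_\gamma$, and $\cL_d(o,H^+)$ is the annihilator of $F_{d-1}$ in
the dual of $M$.

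\begin{prop}\label{prop:compare}
The spaces $\cL_d(o,H^+)$ are the same in the two models.
\end{prop}
\begin{proof}
Let $\xi=w^{-1}x\in\Sigma$. For $0<\tau\le1$ put $\xi_\tau=(1-\tau)\xi+\tau o$. Let $H_\tau$ be
spanned by the roots with $\alpha(\xi_\tau)>(1-\tau)\nu_\alpha$ and the imaginary vectors with
$s>(1-\tau)\nu$. This lattice is stable under $P_{\xi_\tau}$, and so is its variant with weak
inequalities. For small $\tau$ the class of $\{w\}\times S$ shows that evaluation at $\xi$ lies
in $\cL_0(\xi_\tau,H_\tau)$. Here, in the adjoint model, $w$ is chosen in the affine Weyl group
of $G$.

Now let $\tau$ increase to $1$. Apply A) when a vector enters $H_\tau$, and B) when a root of
$G$ leaves it. Apply C) and then D) when $\xi_\tau$ crosses a wall of $G$. Since $o$ is generic,
these walls are crossed one at a time, at moments when $H_\tau$ does not change. Imaginary
vectors never leave.

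In type $D$ the exotic model has one more kind of event. The point $\xi_\tau$ crosses the wall
of a long root $\alpha$, while $\alpha$ leaves $H_\tau$ and $-\alpha$ enters. We may cross
through the sum of the two lattices or through their intersection. This composes the functional
with $\partial_\alpha\circ\alpha=1+s_\alpha$ or with $\alpha\circ\partial_\alpha=1-s_\alpha$,
and keeps $d$. Averaging the two, we cross without changing the functional.

So both models produce the same functional $\varphi_\xi\in\cL_{d(\xi)}(o,H^+)$. In the adjoint
model its class comes from a zero locus in a Bott-Samelson resolution of the Schubert variety
of $\xi$. Over the open orbit the conditions $H_\tau$ all follow from the condition $H_1$, so
the zero locus there is the cell of $\xi$, which has the expected dimension. These classes are
therefore triangular with respect to the cells. Hence the $\varphi_\xi$ with $d(\xi)\ge d$ form
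a basis of the adjoint space $\cL_d$, and this space is contained in the exotic one.

For equality it suffices, by Lemma \ref{lem:paving}, to check that $d_\kappa(wo)=d(w^{-1}x)$
for $wA\subset mA$ and small $\kappa>0$. The roots of $G$ contribute $d(w^{-1}x)$, because none
of them vanishes at $x$, and those with $\alpha(x)=\nu$ are positive on $mA$. In type $D$ a long
root with $\alpha(x)\neq0$ contributes equally to the two terms of $d_\kappa$. The long roots
vanishing at $x$ and negative on $mA$ are $-2y_n$, which contributes to neither term, and
$2y_1-m$, which contributes to both.
\end{proof}

From now on $\cL_d$ refers to the exotic model. Rules B), C), D), A), applied at a wall of $A$,
show that \eqref{eq:DL} acts on $M$ and preserves $F$ for each of $\alpha_0,\dots,\alpha_n$.
These operators and the $y_i$ generate the trigonometric Cherednik algebra of type $C$ with
parameters $\nu_\alpha$. So in type $D$ as well the action (F1) extends to $\tW$.

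\subsection{The second grading}
Write $e^\mu$ for the action of the translation by $\mu\in\Z^n$. The subspace of $M$ on which
translations are unipotent is a submodule containing the constant function. By (F1) it is all
of $M$. So $e^\mu=\exp(\sum\mu_i\theta_i)$ for commuting nilpotent operators $\theta_i$ that
preserve $F$. This formula defines $e^\mu$ for all $\mu\in\RR^n$.

The characteristic function $\mathbf 1_x$ of $x\in\Sigma$ is invariant under $W_B$, by
\eqref{eq:DL} and because $\alpha_i(x)=\nu_{\alpha_i}$ for $i\geq1$. It is also an eigenvector
of the $y_i$. Hence $f\mapsto f\,\mathbf 1_x$ is a surjection $\CC[[\theta]]\to M$, under which
$W_B$ acts by substitutions and $y_i$ acts by the Cherednik operator
\begin{equation}\label{eq:cher}
y_i=\frac{\partial}{\partial\theta_i}
-\sum_{\alpha}\nu_\alpha\,\alpha^\vee_i\,\frac{1-s_\alpha}{1-e^{-\alpha^\vee}}+x_i .
\end{equation}
Here $\alpha$ runs over the positive roots of $W_B$. We use the coordinates
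$v_i=2\sinh(\theta_i/2)$.

\begin{lem}\label{lem:euler}
The degree in $v$ defines a grading $M=\bigoplus M_j$, for which each $F_i$ is a graded subspace
and $M_j\cong L_j$ as $W$-modules. On $\gr^FM$ we have $\omega=E+{}$(terms of degree $>-2$), where
$E$ has degree $-2$ and $E^b$ maps degree $\delta+b$ isomorphically to degree $\delta-b$.
\end{lem}
\begin{proof}
The invariant series $f=4\sum_i\log\cosh(\theta_i/2)$ lowers $F$ by (F3). So $[\Omega,f]$ preserves
$F$. Put $f_i=\partial f/\partial\theta_i$. Then $[y_i,f]=f_i$, and $\sum_i\alpha_i^\vee f_i$ is
divisible by $1-e^{-\alpha^\vee}$. So by \eqref{eq:cher},
\[
\tfrac12[\Omega,f]\equiv\sum_if_i\,y_i\equiv\sum_if_i\frac\partial{\partial\theta_i}
=\sum_iv_i\frac\partial{\partial v_i}\qquad\bmod\ \CC[[\theta]]\rtimes W_B .
\]
Thus the Euler field of the coordinates $v$ acts on $M$ and preserves $F$.

The kernel of $\CC[v]\to M$ is now homogeneous, so it is stable under the lowest components $D_i$ of
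the operators \eqref{eq:cher}. These are the rational Dunkl operators of $W$ with parameter $\nu$.
Therefore $M$ surjects onto $L$, and the dimensions agree.

Since $F$ is graded, the lowest component $\sum D_i^2$ of $\Omega$ raises $F$ by at most $1$. By (F3),
$\sum v_i^2$ lowers $F$ by $1$. These two operators generate the standard $\mathfrak{sl}_2$ on $L$.
They therefore induce an action of $\mathfrak{sl}_2$ on $\gr^FM$, and $E$ is induced by $\sum D_i^2$.
\end{proof}

\begin{prop}\label{prop:weights}
We have
\[
\HHH(\beta)=\sum_{l,i,j}a^lq^{-j}(qt)^{\delta-i}\dim\Hom_W(\Lambda^l\fh,\gr^F_iM_j).
\]
\end{prop}
\begin{proof}
By Proposition \ref{prop:RH} and the paving of $\Fl_\gamma$, the variety $Y$ has no odd cohomology.
Deligne's splitting makes $H^*(Y)=\bigoplus H^{2i,j}$ a bigraded ring, compatibly with $W$. By Theorem
\ref{thm:trinh}, $\bigoplus_iH^{2i,j}\cong L_j$. As $Y$ is smooth, $H^{2,j}$ vanishes unless
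$1\le j\le2$. As $L_1$ has no invariants, we get $\omega\in H^{2,2}$.

Besides the cohomological degree, the space $\Hom_W(\Lambda^l\fh,H^*(Y))$ has two gradings: the index
$j$ of $H^{2i,j}$, and $2\delta$ minus the degree in $v$. Both have the Hilbert function
$c_j=\dim\Hom_W(\Lambda^l\fh,L_j)$. For every $b\geq0$,
\[
\sum_j\min(c_j,c_{j+2b})=\rk E^b\le\rk\omega^b\le\sum_j\min(c_j,c_{j+2b}).
\]
The first inequality holds in each cohomological degree separately, because $E$ is the leading term
of $\omega$. The second holds because $\omega$ is homogeneous for the first grading. So all of these
are equalities. It follows that $E$ and $\omega$ have the same number of Jordan strings of each length
starting in each cohomological degree. It also follows that $\omega$ has the Lefschetz property for the
first grading, as $E$ has for the second. In either grading a string of length $b+1$ then occupies the
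degrees $\delta-b,\delta-b+2,\dots,\delta+b$. The two bigradings thus have equal dimensions, and we
substitute $2\delta-j$ for $j$ in Theorem \ref{thm:trinh}.
\end{proof}

\section{Explicit formulas}

\subsection{Lattice paths}
A lattice path from $(k,0)$ to $(0,n)$ with steps $(-1,0)$ and $(0,1)$ bounds a Young diagram
$\lambda=(k\ge\lambda_1\ge\dots\ge\lambda_n\ge0)$, whose $i$-th row lies between the heights $i-1$ and
$i$. The \emph{level} of a point $(s,s')$ is $s+\nu s'$, and the level of a box is that of its lower left
corner. The $i$-th vertical step begins at the level
\[
b_i=\lambda_i+(i-1)\nu .
\]
We use the following statistics, and write $[P]$ for $1$ if $P$ holds and $0$ otherwise.
\begin{itemize}
\item $h_+(\lambda)$ is the number of boxes with $\frac{\arm}{\leg+1}<\nu<\frac{\arm+1}{\leg}$. Arms are
horizontal, and the right hand side is $\infty$ if $\leg=0$.
\item $\sigma(\lambda)=h_+(\lambda)+\#\{\text{boxes of level}>k\}+\#\{\text{boxes of level}>n\nu\}$.
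\item $v(\lambda)$ is the set of $i\in\{1,\dots,n\}$ with $i=1$ or $\lambda_{i-1}>\lambda_i$.
\item $r_i=\#\{j:b_j<b_i<b_j+\nu\}$ is the number of vertical steps crossing the level $b_i$.
\end{itemize}
The statistic $h_+$ is that of Loehr and Warrington \cite{LW}, and it also occurs in the type $A$ formula
\cite[Theorem 3.1]{Me}. Here is the counterpart of that formula.

\begin{thm}\label{thm:main}
Let $W$ be of type $B_n$, $C_n$ $(n\ge2)$ or $D_n$ $(n\ge3)$. Let $m=2k+1>0$ be prime to $h$, and put
$\nu=m/h$. In types $B_n$ and $C_n$ we have $\HHH(\beta)=\cF$, and in type $D_n$ we have
$\HHH(\beta)=\cF+\cG$, where
\begin{align*}
\cF&=\sum_\lambda q^{-2|\lambda|}(qt)^{\sigma(\lambda)}
\prod_{\substack{i\in v(\lambda)\\ \lambda_i<k}}\left(1+\frac aq(qt)^{[b_i>k]-r_i}\right),\\
\cG&=\sum_{\lambda:\ \lambda_{n-1}>0}q^{n-2|\lambda|}(qt)^{\sigma(\lambda)-\#\{i:\,b_i>m/2\}}
\prod_{i\in v(\lambda)}\left([\lambda_i>0]+\frac aq(qt)^{[b_i>m/2]-r_i}\right).
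\end{align*}
In particular the homology lies in even homological degrees.
\end{thm}

\begin{proof}
We compute the right hand side of Proposition \ref{prop:weights} from the paving with $\kappa\gg0$.

\emph{Step 1: exterior powers.} Let $p_0=(\frac12,\dots,\frac12,0,\dots,0)$. Declare one of its two blocks
of coordinates \emph{marked}, and let this block have size $l$. Let $\bar W\subset W_B$ be the product of
the hyperoctahedral groups of the two blocks. Define a character $\bar\chi$ of $\bar W$ as follows.
Permutations act by the sign on the marked block and trivially on the other. A sign change acts by $-1$ on
the block of halves and by $1$ on the block of zeros. Then $\bar\chi$ induces the representation
$\Lambda^l\fh$ of $W_B$ if the halves are marked. If the zeros are marked, it induces the twist of
$\Lambda^l\fh$ by the character with kernel $W(D_n)$. So $\Hom_W(\Lambda^l\fh,M)$ is the isotypic part
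$M^{\bar\chi}$ for the first marking in type $C$, and the sum of the parts $M^{\bar\chi}$ for both markings
in type $D$.

The group $W_{p_0}=e^{p_0}\bar We^{-p_0}$ inherits a character $\chi$, and $e^{p_0}$ is an isomorphism
$M^{\bar\chi}\to M^\chi$ preserving $F$. For $p\in\tW p_0$, call a coordinate marked if it is congruent
modulo $\Z$ to the marked block. Let $H_p$ be spanned by
\begin{itemize}
\item the roots positive at $p$, and the imaginary vectors with $s\geq1$;
\item the roots vanishing at $p$ that belong to the first $V$;
\item the short roots vanishing at $p$, and the vectors $e_i\wedge e_{-i}$, that involve only unmarked
coordinates.
\end{itemize}
This lattice is $P_p$-stable. Put $H=H_{p_0}$. A root $\alpha$ vanishing at $p_0$ lies in $H$ exactly when
$\chi(s_\alpha)=1$. The set $\Pi$ of Lemma \ref{lem:paving} is
\[
\Pi=\{p\in\tW p_0:\ k\ge p_1\ge\dots\ge p_n\ge0,\text{ the marked coordinates are distinct}\}.
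\]

Among the roots vanishing at $p_0$, take those positive on $A$ and not in $H$, and let $\Delta$ be the
product of their $\alpha-\nu_\alpha$. Let $\Delta'$ be the same product over those negative on $A$ and in
$H$. By \eqref{eq:DL}, the space $\Delta\,\CC[y]^{W_{p_0}}$ is $\chi$-isotypic. By comparing leading terms,
it is the whole isotypic part of $\CC[y]$. So it maps onto $M^\chi$.

If $\varphi\in\cL_{d+\deg\Delta}(o,H^+)$, rules B), A), C) show that $f\mapsto\varphi(\Delta f)$ lies in
$\cL_d(p_0,H)$. Conversely, let $\psi\in\cL_d(p_0,H)$. Adding the vectors $e_i\wedge e_{-i}$ to $H^+$ does
not change the set $X(o,H^+)$, because the first component of $\gamma^e+s$ is topologically nilpotent. So
rules D), B), A) give $\varphi=\psi\circ\partial_{p_0}\circ\Delta'\in\cL_{d+\deg\Delta}(o,H^+)$. Moreover
$\varphi(\Delta f)=\partial_{p_0}(\Delta\Delta')\,\psi(f)$, and the first factor is a nonzero constant. In
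view of Proposition \ref{prop:compare}, we have shown that
\begin{equation}\label{eq:ann}
\cL_d(p_0,H)\ \text{ is the annihilator of }\ M^\chi\cap F_{d+\deg\Delta-1}\ \text{ in the dual of }M^\chi .
\end{equation}

\emph{Step 2: the cells detect the second grading.} Put $\|p\|=\sum|p_i|$. For $p=wp_0$ let $\ev_p$ be
evaluation of $W_{p_0}$-invariants at $w^{-1}x$. Distinct points $p$ in the closure of $mA$ give distinct
evaluations. Take $\kappa$ large, and let $\psi_p$ be the functional of the closure of the cell of
$p\in\Pi$.

If $p'\in\Pi$ lies in this closure, then $p'$ is below $p$ in the Bruhat order based at $x^\kappa$. So it is
no farther from $x^\kappa$ than $p$ is, which for large $\kappa$ forces $\|p'\|\ge\|p\|$. All our gradings
together generate a two-dimensional torus, which preserves the closure. Localize for this torus and then
restrict to $\CC^*$. The evaluation points stay distinct, so the coefficients stay finite, and we get
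\begin{equation}\label{eq:supp}
\psi_p\in\operatorname{span}\{\ev_{p'}:\ p'\in\Pi,\ \|p'\|\ge\|p\|\}.
\end{equation}
By \eqref{eq:ann} the $\psi_p$ span the dual of $M^\chi$. So $M^\chi$ is a sum of eigenspaces of
$\CC[y]^{W_{p_0}}$, of dimension at most one, with eigenvalues $\ev_p$ for $p\in\Pi$. Let $M^\chi_{[j]}$ be
the sum of those with $2\|p\|\le j$. We claim that
\begin{equation}\label{eq:newton}
e^{p_0}M^{\bar\chi}_{\le j}\subset M^\chi_{[j]}.
\end{equation}

The power $v_i^b$ is a combination of the exponentials $e^{s\theta_i}$ with $|s|\le b/2$ and
$s\in b/2+\Z$. So the left hand side lies in the span of the $\chi$-components of the vectors
$e^\mu\mathbf 1_x$, for $\mu\in\Z^n$ with $2\|p_0-\mu\|\le j$. By \eqref{eq:DL}, for $u\in\tW$ the function
$u\,\mathbf 1_x$ is supported on points $w^{-1}x$ with $w\le u^{-1}$ in the Bruhat order based at $A$. We may
assume $wA\subset mA$, since this is the minimal $w$ giving its point. The reflection of a point $p$ in a wall
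separating it from $A$ lies in the convex hull of $W_Bp$. Hence $\|wp_0\|\le\|u^{-1}p_0\|$. Taking
$u\in W_{p_0}e^\mu$ proves \eqref{eq:newton}.

Consequently
\[
\dim M^{\bar\chi}_{\le j}\le\dim M^\chi_{[j]}\le\#\{p\in\Pi:2\|p\|\le j\}.
\]
By Lemma \ref{lem:euler}, $M$ has the graded $W$-character of $\CC[v]/(v_1^m,\dots,v_n^m)$. The
$\bar\chi$-part of that ring has a basis of symmetrized monomials with exponents $2p$, $p\in\Pi$. So the two
outer terms are equal, after summing over both markings in type $D$. All the inequalities are therefore
equalities, and so is \eqref{eq:newton}. In particular the $\psi_p$ form a basis of the dual of $M^\chi$.
This basis is adapted to $F$ by \eqref{eq:ann} and to the subspaces $M^\chi_{[j]}$ by \eqref{eq:supp}. Since
$F$ is graded, Proposition \ref{prop:weights} becomes
\begin{equation}\label{eq:sum}
\HHH(\beta)=\sum_pa^lq^{-2\|p\|}(qt)^{\delta-i(p)},\qquad i(p)=d_\kappa(p)+\deg\Delta .
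\end{equation}
The sum is over all $l$, the one or two markings, and $p\in\Pi$.

\emph{Step 3: dimensions of the cells.} We sort the contributions to $d_\kappa(p)$ for large $\kappa$.
A \emph{constant} is a number independent of $p$, of $l$ and of the marking.
\begin{itemize}
\item The roots $y_i-y_j+s$ contribute
$D(p)=\#\{\alpha(x)>0>\alpha(p)\}-\#\{\alpha(x)>\nu,\ \alpha\notin H_p\}$.
\item The roots $y_i+y_j+s$ contribute a constant minus $\binom l2$.
\item The long roots contribute a constant minus $2\|p\|$ to the first term of $d_\kappa$.
\item In the first $V$, the vector $z^{-s}e_i$ is counted in the second term if $p_i<s<(n-i)\nu$.
\item In the second $V$, the vector $z^se_{-i}$ is counted if $k-(i-1)\nu<s<p_i$. The number of vectors
$z^{-s}e_i$ counted is a constant minus $\lfloor p_i\rfloor$.
\end{itemize}
Here $i,j>0$, and nothing else contributes. Also $\deg\Delta=l(l-1)+2\sum(p_i-\lfloor p_i\rfloor)$. So, up to
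a constant,
\begin{multline}\label{eq:i}
i(p)=D(p)+\binom l2-\sum_{i=1}^n\Big(\lfloor p_i\rfloor+\#\{s\in\Z:p_i<s<(n-i)\nu\}\\
+\#\{s\in\Z:k-(i-1)\nu<s<p_i\}\Big).
\end{multline}
The constant is fixed by $i(0)=\delta$ for $l=0$. Indeed, $F_0$ is spanned by the constant function, which is
killed by all $v_i$ and so spans $M_{2\delta}$. By Lemma \ref{lem:euler}, $E^\delta$ takes it to a nonzero
element of $\gr^F_\delta M_0$.

First let $l=0$ and $p=\lambda\in\Z^n$. Give the monomial $\mathsf x^s\mathsf y^{s'}$ the level $s+\nu s'$. Let
$\pos$ denote the sum of the coefficients of the monomials of positive level, and let a bar invert $\mathsf x$
and $\mathsf y$. Let $Q$ be the sum of the monomials of the lower left corners of the boxes of $\lambda$. Put
\[
\mathsf b=\sum_i\mathsf x^{\lambda_i}\mathsf y^{i-1}=\frac{1-\mathsf y^n}{1-\mathsf y}-(1-\mathsf x)Q .
\]
For $\alpha=y_i-y_j+s$ we have $\alpha(x)=b_j-b_i+\alpha(\lambda)$. Hence
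\[
D(\lambda)=\pos\Big((1-\mathsf y^{-1})\,\mathsf b\,\bar{\mathsf b}\sum_{s\ge1}\mathsf x^{-s}\Big).
\]
Expanding, we find
\[
D(\lambda)-D(0)=\pos\big(\mathsf T-Q\mathsf y^{-n}-\bar Q\,\mathsf x^{-1}\mathsf y^{n-1}\big),
\]
where
\[
\mathsf T=Q+\frac{\bar Q}{\mathsf x\mathsf y}-(1-\mathsf x^{-1})(1-\mathsf y^{-1})Q\bar Q
=\sum_{\text{boxes}}\big(\mathsf x^{-\arm-1}\mathsf y^{\leg}+\mathsf x^{\arm}\mathsf y^{-\leg-1}\big)
\]
is the tangent character of the Hilbert scheme of the plane \cite{ES}. The two levels attached to a box are
nonzero, because $n<h$, and their sum is negative. So $\pos(\mathsf T)=|\lambda|-h_+(\lambda)$. The term
$Q\mathsf y^{-n}$ counts the boxes of level greater than $n\nu$. The term
$\bar Q\,\mathsf x^{-1}\mathsf y^{n-1}$ counts the pairs $(i,s)$ with $1\le s\le\lambda_i$ and $s<(n-i)\nu$, and
cancels the change in the first cardinality in \eqref{eq:i}. The change in the second cardinality counts the
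boxes of level greater than $k$. Altogether
\[
\delta-i(\lambda)=\sigma(\lambda).
\]

\emph{Step 4: marked coordinates.} Let $J$ be the set of marked coordinates of $p$, and $\epsilon_J$ its
indicator vector. If the halves are marked, write $p=\lambda+\frac12\epsilon_J$. Then $p\in\Pi$ means that
$\lambda$ is a diagram in the rectangle, $J\subset v(\lambda)$, and $\lambda_j<k$ for $j\in J$. If the zeros are
marked, write $p=\lambda-(\frac12,\dots,\frac12)+\frac12\epsilon_J$. Then $p\in\Pi$ means that $\lambda$ is a
diagram in the rectangle, $J\subset v(\lambda)$, and $J$ contains every $j$ with $\lambda_j=0$.

In both cases $D(p)$ and $D(\lambda)$ differ only through the roots $y_i-y_j+s$ that vanish at $\lambda$ and have
$j\in J$. Such a root has the value $b_j-b_i$ at $x$. This value is not $0$, and it is not $\nu$ because
$j\in v(\lambda)$. The root adds $[0<b_j-b_i<\nu]$ if $i\notin J$, and $[0<b_j-b_i<\nu]-[b_j>b_i]$ if $i\in J$.
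Therefore
\[
D(p)+\binom l2=D(\lambda)+\sum_{j\in J}r_j .
\]
For the first marking, \eqref{eq:i} now gives
\[
\delta-i(p)=\sigma(\lambda)+\sum_{j\in J}\big([b_j>k]-r_j\big),\qquad 2\|p\|=2|\lambda|+l .
\]
For the second marking, where $(n-1)\nu=m/2$, it gives
\[
\delta-i(p)=\sigma(\lambda)-\sum_{i\notin J}[b_i>m/2]-\sum_{j\in J}r_j,\qquad 2\|p\|=2|\lambda|-n+l .
\]
Summing over $J$ in \eqref{eq:sum} yields $\cF$ and $\cG$.
\end{proof}

\subsection{Symmetry and examples}
At $a=0$ in types $B$ and $C$, the symmetry between $q$ and $t$ is realized by a half-turn of the path. Let
$\lambda^c$ be the complement of $\lambda$ in the rectangle, so that $\lambda^c_i=k-\lambda_{n+1-i}$.

\begin{cor}
In types $B_n$ and $C_n$ we have
\[
q^{\delta}\,\HHH(\beta)\big|_{a=0}=\sum_\lambda q^{\sigma(\lambda^c)}\,t^{\sigma(\lambda)} .
\]
\end{cor}
\begin{proof}
By Step 3,
\begin{equation}\label{eq:virt}
|\lambda|-\sigma(\lambda)=\pos\big(\mathsf T-Q\mathsf x^{-k}-Q\mathsf y^{-n}\big).
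\end{equation}
Passing to $\lambda^c$ replaces $Q$ by
$\frac{(1-\mathsf x^k)(1-\mathsf y^n)}{(1-\mathsf x)(1-\mathsf y)}-\mathsf x^{k-1}\mathsf y^{n-1}\bar Q$. Direct
substitution shows that the expression under $\pos$ does not change. Hence
$\sigma(\lambda^c)=\sigma(\lambda)+nk-2|\lambda|$.
\end{proof}

Put $\langle j\rangle=(q^j-t^j)/(q-t)$. For $B_2$ and $m=5$ the diagrams $\emptyset$, $(1)$, $(2)$, $(1,1)$,
$(2,1)$, $(2,2)$ have $\sigma=0,1,2,1,3,4$, and
\[
q^4\HHH(\beta)=\langle5\rangle+qt+a\big(\langle4\rangle+\langle2\rangle\big)+a^2 .
\]
For $D_3=A_3$ and $m=3$ we find
\[
q^3\cF=\langle4\rangle+a\langle3\rangle,\qquad q^3\cG=qt+a\langle2\rangle+a^2 .
\]
Their sum agrees with Mellit's formula for the $(3,4)$-torus knot. For $m=7$ and $a=0$ the polynomial
$q^\delta\HHH(\beta)$ equals
\begin{align*}
&\langle10\rangle+qt\langle6\rangle+qt\langle4\rangle&&\text{in type }B_3,\\
&\langle13\rangle+2qt\langle9\rangle+qt\langle7\rangle+2q^2t^2\langle5\rangle+q^3t^3+q^4t^4&&\text{in type }D_4 .
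\end{align*}

\section{Concluding remarks}
The earlier extensions of \cite{Me} that we know stay in type $A$. Hogancamp and Mellit \cite{HM} treated
positive torus links and symmetrically colored torus knots. Caprau, Gonz\'alez, Hogancamp and Mazin \cite{CGHM}
treated the knots attached to paths under an arbitrary line. For other Weyl groups, the Euler characteristic of
the homology of $\beta$ was found by Trinh \cite{Tr}, and it underlies the rational Catalan combinatorics of
\cite{GLTW}. A relation between the homology itself and the rational Cherednik algebra was proposed in \cite{GORS}
for type $A$ and in \cite{Tr} in general. The isomorphism $\cM\cong Y$ is the Coxeter case of a conjecture in
\cite{BBMY}. For us these comparisons are steps toward Theorem \ref{thm:main}.

Several ideas in Section 2 are borrowed. The representation $\Lambda^2V\oplus V\oplus V$ is Kato's \cite{Ka}.
Affine Springer theory for an arbitrary representation comes from the study of Coulomb branches \cite{BFN,GK},
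where Webster \cite{We} builds bases from straight paths in an apartment. The coordinates $2\sinh(\theta_i/2)$ are
those in which Jacobi polynomials are expanded in Jack polynomials \cite{BO}.

The right hand side of \eqref{eq:virt} is the expected dimension of a cell in the Hilbert scheme of the fat point
$\mathsf x^k=\mathsf y^n=0$. In this sense $\cF$ resembles the formula of Oblomkov, Rasmussen and Shende \cite{ORS},
with the plane curve replaced by a complete intersection of dimension zero. We make no claim about the actual
cohomology of that Hilbert scheme.

Stump \cite{St} defined $q,t$-Fuss-Catalan numbers of reflection groups by means of alternating polynomials. We
expect them to equal $q^\delta\HHH(\beta)|_{a=0}$ for $m\equiv1\pmod h$, but we have not proved this. If they do,
Theorem \ref{thm:main} provides both statistics for them in types $B$ and $D$.

The natural final statement would be a cancellation-free formula for every Weyl group, and we do not reach it. Our
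method needs the parameter $\kappa$, and we know no substitute for it in the exceptional types. We also do not treat
exponents sharing a factor with $h$, or integer coefficients.

\end{document}
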